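\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumitem}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\setlist[enumerate,1]{label=\textnormal{(\alph*)},ref=\textnormal{(\alph*)}}

\newcommand{\sh}{\operatorname{sh}}
\newcommand{\SH}{\textnormal{SH}}
\newcommand{\np}{\textnormal{NP}}
\newcommand{\pspace}{\textnormal{PSPACE}}
\newcommand{\expspace}{\textnormal{EXPSPACE}}
\newcommand{\twoexpspace}{\textnormal{2EXPSPACE}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\first}{\mathsf{first}}
\newcommand{\idle}{\mathsf{idle}}
\newcommand{\wait}{\mathsf{wait}}
\newcommand{\done}{\mathsf{done}}
\newcommand{\Hor}{\mathrm{Hor}}
\newcommand{\Ver}{\mathrm{Ver}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{clm}[thm]{Claim}
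\theoremstyle{definition}
\newtheorem{prb}[thm]{Problem}

\begin{document}
\title[On the complexity of the star height problem]{%
On the computational complexity of the star height problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix an integer $h\ge1$. The star height problem asks whether a given regular
language has a regular expression in which stars are nested at most $h$ deep.
We determine its complexity. The problem is \twoexpspace-complete if the
language is given by a regular expression or a nondeterministic automaton, and
\expspace-complete if it is given by a deterministic automaton. Both results
hold over a two-letter alphabet. The upper bounds are due to Kirsten, and we
supply the matching lower bounds. The construction also shows that rewriting an
expression to star height one, when this is possible, can increase its length
by three exponentials.
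\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the cost of computing the star height of a regular
language. Regular expressions are built from $\varnothing$, the empty word
$\varepsilon$, and letters by union, concatenation, and star. The \emph{star
height} of an expression is the nesting depth of its stars. The star height
$\sh(L)$ of a regular language $L$ is the least star height of an expression
for $L$. Eggan \cite{Eggan} introduced this invariant in 1963 and asked how to
determine it. For a fixed integer $h$ we obtain the following decision problem:
\begin{center}
\begin{tabular}{@{}ll@{}}
\multicolumn{2}{@{}l}{$\SH(h)$}\\
Input: & A regular language $L$.\\
Problem: & Is $\sh(L)\le h$?
\end{tabular}
\end{center}
The language may be given by an expression, by a nondeterministic finite
automaton (NFA), or by a deterministic one (DFA). Since $\SH(0)$ only asks
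whether $L$ is finite, we assume $h\ge1$. Three questions suggest themselves:
\begin{itemize}
\item For which complexity class is $\SH(h)$ complete?
\item Does the answer depend on $h$, or on the way $L$ is given?
\item How long can an expression of least star height have to be?
\end{itemize}

\noindent
Hashiguchi proved that $\SH(1)$ is decidable \cite{Has82}, and later that
$\SH(h)$ is decidable for every $h$ \cite{Has88}. The best known upper bounds
are due to Kirsten. As usual, \expspace{} and \twoexpspace{} stand for space
$2^{q(n)}$ and $2^{2^{q(n)}}$ with $q$ a polynomial.

\begin{thm}[Kirsten \cite{Kir05,Kir10}]\label{thm:kirsten}
Given an NFA with $n$ states and an integer $h$, one can decide in space
$2^{2^{O(n)}}$ whether its language has star height at most $h$. For a DFA the
problem is in \expspace.
\end{thm}

\noindent
Kirsten reduces $\SH(h)$ to the limitedness problem for nested distance desert
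automata, which he shows to be in \pspace. Starting from a DFA, the reduction
costs one exponential. Boja\'nczyk \cite{Boj} gave another proof of
decidability by means of games.

The known lower bounds are far smaller. For an NFA, $\SH(h)$ is \pspace-hard
\cite{Kir05}. Gruber \cite{Gruber} proved that the problem is \np-complete for
bideterministic automata when $h$ is part of the input. We know of no stronger
lower bounds in the literature.

Our main result says that both of Kirsten's bounds are optimal. Hardness always
refers to polynomial time many-one reductions.

\begin{thm}\label{thm:main}
Fix $h\ge1$.
\begin{enumerate}
\item\label{it:nfa} For languages given by regular expressions or by NFAs,
$\SH(h)$ is \twoexpspace-complete.
\item\label{it:dfa} For languages given by DFAs, $\SH(h)$ is
\expspace-complete.
\end{enumerate}
Both statements hold over the alphabet $\{0,1\}$.
\end{thm}

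\noindent
By the space hierarchy theorem it follows that the star height of the language
of an expression cannot be computed in exponential space. For a DFA it cannot
be computed in polynomial space. Nor does it help to supply a finite monoid
that recognizes the language:

\begin{thm}\label{thm:monoid}
$\SH(1)$ is \expspace-complete for languages $\eta^{-1}(F)$ given by the
multiplication table of a finite aperiodic monoid $T$, a morphism
$\eta\colon A^*\to T$, and a set $F\subseteq T$.
\end{thm}

\noindent
Both theorems are proved in Section~\ref{sec:main}. In Section~\ref{sec:length}
we turn to the third question:

\begin{thm}\label{thm:length}
For all large $n$ there is a language of star height one that has a regular
expression of length $n^{O(1)}$ and a DFA of size $2^{O(n)}$, while every
expression of star height one for it contains at least $2^{2^{2^{n-1}}}$ stars.
\end{thm}

The proofs have two parts. In Section~\ref{sec:choice} we force an expression
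of star height one to solve a constraint problem. Such an expression must cut a
long periodic word into short pieces, and the phase at which it cuts amounts to
a choice. The pieces can be recombined. So the language can be designed to
punish any two conflicting choices. As far as we know, this mechanism is new.

In Section~\ref{sec:machines} we make these constraints simulate a Turing
machine. Here we use an idea from Steindl's proof that the subpower membership
problem for the Brandt monoid $B_2^1$ is \pspace-complete \cite{Steindl}, which
in turn adapts an argument from \cite{BKMS}. In that proof each coordinate of a
direct power of $B_2^1$ stores one bit, and a generator can change a bit only
if it has the expected value. A product that avoids zero is thereby made to
count through all $2^n$ truth assignments. We use the same counter to recognize
choices that are exactly $2^n$ steps apart. A failure of the counter is visible
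in a single coordinate, and so our language has a short expression. The method
of searching a computation for a local error goes back to Meyer and Stockmeyer
\cite{MS}.

\section{Languages of star height one or two}
\label{sec:choice}

In this section we translate constraint problems into regular languages.

A \emph{choice system} $\cS=(X,C,U,V)$ consists of nonempty finite sets $X$ and
$C$ and finite sets
\[
U\subseteq X^*\times C,\qquad V\subseteq C\times X^+\times C .
\]
A \emph{solution} for a word $x_1\cdots x_\ell\in X^*$ is a sequence
$c_0,\ldots,c_\ell$ in $C$ such that
\begin{align*}
(x_1\cdots x_j,\,c_j)&\notin U &&\text{for } 0\le j\le\ell,\\
(c_i,\,x_{i+1}\cdots x_j,\,c_j)&\notin V &&\text{for } 0\le i<j\le \ell .
\end{align*}
We call $\cS$ \emph{blocked} if some word has no solution. We call $\cS$
\emph{stable} if there are $B\ge1$ and $\diamond\in C$ with the following
property: for each $x\in X^B$ there are $c_0,\ldots,c_{B-1}\in C$ such that
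\[
c_0,\ldots,c_{B-1},\underbrace{\diamond,\ldots,\diamond}_{|y|+1}
\]
is a solution for $xy$ for every $y\in X^*$.

Let $m:=|C|+1$, and identify $C$ with $\Z_m\setminus\{0\}$. We add new letters
to $X$ and obtain the alphabet
\[
A:=X\cup\{b,e\}\cup\{a_c\mid c\in\Z_m\}.
\]
For $w\in A^*$ we use the following terms.
\begin{itemize}
\item The \emph{skeleton} $\bar w$ arises from $w$ by erasing all letters
outside $X$.
\item The word $w$ is \emph{orderly} if $d=c+1$ for each of its factors
$a_ca_d$.
\item A \emph{defect} of \emph{type} $c$ is an occurrence of the factor $ba_c$.
Its \emph{position} is the number of letters from $X$ to its left.
\item The word $w$ is \emph{clean} if it is orderly and has no defect.
\end{itemize}
Note that defects cannot overlap. A word $w$ is \emph{bad} if it is orderly and
one of the following holds:
\begin{enumerate}[label=\textnormal{(B\arabic*)},ref=\textnormal{(B\arabic*)}]
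\item\label{B1} $w=u\,ba_c\,u'$ has exactly one defect, and $c=0$ or
$(\bar u,c)\in U$;
\item\label{B2} $w=u\,ba_c\,v\,ba_d\,u'$ has exactly two defects, and
$(c,\bar v,d)\in V$.
\end{enumerate}
Let $L_\cS$ be the set of all words over $A$ that are not bad. The type $0$
plays a special role. It is forbidden for a single defect, but it never occurs
in \ref{B2}.

\begin{prp}\label{prp:choice}
For every choice system $\cS$ the language $L_\cS$ has star height $1$ or $2$.
The star height is $1$ if $\cS$ is stable, and $2$ if $\cS$ is blocked.
\end{prp}

We first show how to cover the clean words by a single star, at the price of
defects of one prescribed type. For $c\in\Z_m$ let $T_c$ be the set of words of
length less than $m$ over $\{a_d\mid d\ne c\}$. Define
\begin{align*}
G_c&:=T_c\,\bigl(\{b\}\cup\{e,a_c\}T_c\bigr)^*,\\
H_c&:=T_c\,\bigl(\{b\}\cup(\{e,a_c\}\cup X)T_c\bigr)^*.
\end{align*}
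These languages have star height one. We have $G_c\subseteq H_c$, and the words
in $G_c$ have empty skeleton.

\begin{lma}\label{lma:cover}
Let $c\in\Z_m$.
\begin{enumerate}
\item\label{it:cover1} Every clean word lies in $H_c$. If its skeleton is
empty, it lies in $G_c$.
\item\label{it:cover2} Every defect of a word in $H_c$ has type $c$.
\end{enumerate}
\end{lma}

\begin{proof}
\ref{it:cover1} Cut a clean word in front of every letter outside
$\{a_d\mid d\ne c\}$. In an orderly word, any $m$ consecutive letters of the
form $a_d$ include $a_c$. Hence the part before the first cut lies in $T_c$,
and each later piece is a letter followed by a word from $T_c$. A piece that
starts with $b$ is equal to $b$, since there are no defects.

\ref{it:cover2} Each letter $b$ is a whole factor under the star. The next
letter, if any, starts another such factor. So it belongs to
$\{b,e,a_c\}\cup X$.
\end{proof}

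Words that are not clean can be covered regardless of the constraints.

\begin{lma}\label{lma:unclean}
There is a language $L_1\subseteq L_\cS$ of star height at most one that
contains every word of $L_\cS$ which is not clean.
\end{lma}

\begin{proof}
The words that are not orderly are covered by the languages $A^*a_ca_dA^*$ with
$d\ne c+1$. The words with at least three defects are covered by the languages
$A^*ba_cA^*ba_{c'}A^*ba_{c''}A^*$. All of these are subsets of $L_\cS$.

Choose $\Delta\ge1$ greater than the length of every word that occurs in $U$ or
$V$. For $z=z_1\cdots z_\ell\in X^*$ let
\[
E(z):=\begin{cases}
G_0z_1G_0\cdots z_\ell G_0 &\text{if } \ell<\Delta,\\
G_0z_1G_0\cdots G_0z_\Delta H_0 &\text{if } \ell\ge\Delta.
\end{cases}
\]
Only finitely many languages arise in this way. By Lemma~\ref{lma:cover},
$E(z)$ contains all clean words with skeleton $z$, and the defects of its words
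have type $0$. Moreover,
\begin{equation}\label{eq:skeleton}
v\in E(z)\quad\text{implies}\quad \bar v=z\ \text{ or }\ |\bar v|\ge\Delta .
\end{equation}

Let $w=u\,ba_c\,u'\in L_\cS$ be orderly with exactly one defect. Then $c\ne0$
and $(\bar u,c)\notin U$, and $w$ lies in
\begin{equation}\label{eq:one}
E(\bar u)\,ba_c\,H_0 .
\end{equation}
Consider any word in \eqref{eq:one}. If the displayed defect is its only one,
then it is not bad by \eqref{eq:skeleton}. Otherwise it has at least two
defects, one of them of type $0$, and again it is not bad.

Let $w=u\,ba_c\,v\,ba_d\,u'\in L_\cS$ be orderly with exactly two defects. Then
$(c,\bar v,d)\notin V$, and $w$ lies in
\begin{equation}\label{eq:two}
H_0\,ba_c\,E(\bar v)\,ba_d\,H_0 .
\end{equation}
A word in \eqref{eq:two} has either at least three defects or just the two
displayed ones. In the second case it is not bad by \eqref{eq:skeleton}.

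Let $L_1$ be the union of the finitely many languages used above.
\end{proof}

Next we extract solutions from an expression. The second assertion of the lemma
is needed only in Section~\ref{sec:length}.

\begin{lma}\label{lma:extract}
Assume $L_\cS$ has an expression of star height at most one with $S$ stars.
Then every word $x_1\cdots x_\ell\in X^*$ has a solution $c_0,\ldots,c_\ell$.
It can be chosen so that $(c_{j-1},x_j,c_{j-1})\in V$ holds for fewer than $S$
indices $j$.
\end{lma}

\begin{proof}
Distribute concatenation over union. This writes $L_\cS$ as a finite union of
languages
\begin{equation}\label{eq:term}
w_0F_1^*w_1\cdots F_r^*w_r,
\end{equation}
where $r\le S$, the $w_i$ are words, and the $F_i$ are finite sets. Choose
$N>2S$ greater than the lengths of all the $w_i$ and of all words in the $F_i$.
Let
\[
\pi:=b^Ne\,(a_0a_1\cdots a_{m-1})^N,\qquad
w:=\pi^Nx_1\pi^Nx_2\cdots x_\ell\pi^N .
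\]
We number the displayed blocks $\pi^N$ from $0$ to $\ell$. The word $w$ is
clean, and so it lies in one of the languages \eqref{eq:term}. Write
$w=w_0v_1w_1\cdots v_rw_r$ with $v_i\in F_i^*$. Fix a factorization of each
$v_i$ into words from $F_i$, and call the ends of these words \emph{cuts}.

There are $2r<N$ boundaries between the factors $w_0,v_1,\ldots,v_r,w_r$. Hence
block $j$ contains a copy of $\pi$ that lies within one of these factors. As
$\pi$ is longer than every $w_i$, the factor is $v_{i(j)}$ for some index
$i(j)$. Consecutive cuts of $v_{i(j)}$ are less than $N$ apart. Thus this copy
of $\pi$ contains
\begin{itemize}
\item a cut $\lambda_j$ directly after a letter $b$, and
\item a later cut $\lambda'_j$ directly before a letter $a_{c_j}$ with
$c_j\in\Z_m$.
\end{itemize}

For a set $J\subseteq\{0,\ldots,\ell\}$, delete from $w$ the factor between
$\lambda_j$ and $\lambda_j'$ for every $j\in J$. Only whole words from the sets
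$F_i$ are removed. So the result still lies in \eqref{eq:term} and is not bad.
It is orderly and has skeleton $x_1\cdots x_\ell$. It has one defect for each
$j\in J$, with position $j$ and type $c_j$, and no others. For $J=\{j\}$,
condition \ref{B1} yields $c_j\in C$ and $(x_1\cdots x_j,c_j)\notin U$. For
$J=\{i,j\}$ with $i<j$, condition \ref{B2} yields
$(c_i,x_{i+1}\cdots x_j,c_j)\notin V$. Therefore $c_0,\ldots,c_\ell$ is a
solution.

Finally assume $i(j-1)=i(j)$. Concatenate the prefix of $w$ up to
$\lambda_{j-1}$, the factor from $\lambda'_{j-1}$ to $\lambda_j$, and the
suffix from $\lambda'_{j-1}$ on. This word lies in \eqref{eq:term} and is
orderly. It has exactly two defects, both of type $c_{j-1}$, and the skeleton
between them is $x_j$. Hence $(c_{j-1},x_j,c_{j-1})\notin V$. Since
$1\le i(0)\le\cdots\le i(\ell)\le S$, we have $i(j-1)\ne i(j)$ for fewer than
$S$ indices $j$.
\end{proof}

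\begin{proof}[Proof of Proposition~\ref{prp:choice}]
With $Y:=X\cup\{e\}$, the set of words without defects is
\begin{equation}\label{eq:Z}
Z:=\bigl(Y\cup\{a_c\mid c\in\Z_m\}\cup bb^*Y\bigr)^*b^* .
\end{equation}
By Lemma~\ref{lma:unclean} we have $L_\cS=Z\cup L_1$. So $L_\cS$ is infinite
and has star height at most $2$. If $\cS$ is blocked, then $\sh(L_\cS)=2$ by
Lemma~\ref{lma:extract}.

Assume $\cS$ is stable. For each $x=x_1\cdots x_B\in X^B$ take
$c_0,\ldots,c_{B-1}$ as in the definition, and form the languages
\begin{gather*}
G_{c_0}x_1G_{c_1}\cdots x_\ell G_{c_\ell}\qquad(0\le\ell<B),\\
G_{c_0}x_1G_{c_1}\cdots G_{c_{B-1}}x_BH_\diamond .
\end{gather*}
Let $L_2$ be the union of all of them. By Lemma~\ref{lma:cover}, $L_2$ contains
every clean word. The same lemma shows that for each $w\in L_2$ there is a
solution for $\bar w$ whose entry with index $j$ is the type of every defect of
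$w$ at position $j$. This rules out \ref{B1}. It also rules out \ref{B2} for
defects at different positions. Defects at the same position cannot satisfy
\ref{B2}, since $V\subseteq C\times X^+\times C$. Hence $L_2\subseteq L_\cS$,
and $L_\cS=L_1\cup L_2$ has star height one.
\end{proof}

\section{Choice systems for Turing machines}
\label{sec:machines}

Throughout this section let $n\ge1$ and
\[
D:=2^n,\qquad K:=2^D .
\]
Let $M$ be a deterministic one-tape Turing machine that starts on cell $0$ of a
blank tape in a nonhalting state. We assume that $M$ never tries to leave the
cells $0,\ldots,K-1$, and that it eventually accepts or rejects. We construct a
choice system that is stable if $M$ accepts and blocked if $M$ rejects.

\subsection*{Detecting errors}
Let $\Gamma$ be the set of cell descriptions. A description is a tape symbol,
together with the state of $M$ if the head is on the cell. Let $\beta$ describe
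a blank cell without the head, and let $\alpha$ describe cell $0$ at the start.
A description is \emph{accepting} or \emph{rejecting} if it contains such a
state. Let $\varphi\colon\Gamma^3\to\Gamma$ be the usual rule that computes the
next description of a cell from the current descriptions of the cell and its
two neighbors. Define a sequence in $\Gamma$ by
\begin{gather*}
y_{-1}:=\beta,\qquad y_0:=\alpha,\qquad y_1:=\cdots:=y_K:=\beta,\\
y_{j+K}:=\varphi(y_{j-2},y_{j-1},y_j)\quad\text{for } j\ge1 .
\end{gather*}
The head never moves left from cell $0$ and never enters cell $K$. By
induction, $y_{i(K+1)+p}$ therefore describes cell $p$ at time $i$ for
$0\le p\le K$, up to the time when $M$ halts. Let $y_r$ be the first accepting
or rejecting term. Then $r>K$.

The \emph{detector} is a nondeterministic device that reads words over
$\Gamma$. Its set $Q$ of states consists of
\[
\first,\qquad \idle(\gamma,\gamma'),\qquad \wait(\gamma),\qquad \done
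\qquad(\gamma,\gamma'\in\Gamma).
\]
The initial states are $\first$ and $\idle(\beta,\alpha)$. The detector also
has a counter modulo $K$ that starts at $0$. Let $\iota(q):=1$ if $q$ is
$\first$ or of the form $\wait(\gamma)$, and $\iota(q):=0$ otherwise. A step
from state $q$ reads a letter $y$ and adds $\iota(q)$ to the counter. Let
$o:=1$ if the counter changes from $K-1$ to $0$, and $o:=0$ otherwise. The next
state is any member of a set $\delta(q,y,o)$, which is given by the following
transitions:
\begin{align*}
\first&\to\first &&\text{if $y=\beta$ and $o=0$,}\\
\first&\to\done &&\text{if $y\ne\beta$,}\\
\idle(\gamma,\gamma')&\to\idle(\gamma',y) &&\text{if $y$ is not rejecting,}\\
\idle(\gamma,\gamma')&\to\wait(\varphi(\gamma,\gamma',y))
 &&\text{if $y$ is not rejecting,}\\
\idle(\gamma,\gamma')&\to\done &&\text{if $y$ is accepting,}\\
\wait(\gamma)&\to\wait(\gamma) &&\text{if $o=0$ and $y$ is not rejecting,}\\
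\wait(\gamma)&\to\done &&\text{if $o=1$ and $y\ne\gamma$,}\\
\done&\to\done &&\text{always.}
\end{align*}
A \emph{run} on a word starts in an initial state and reads the whole word.

\begin{lma}\label{lma:detector}\mbox{}
\begin{enumerate}
\item\label{it:det1} No run on a prefix of $y_1\cdots y_{r-1}$ ends in $\done$.
\item\label{it:det2} If $M$ rejects, then there is no run on $y_1\cdots y_r$.
\item\label{it:det3} If $M$ accepts, then every word in $\Gamma^r$ has a run
that ends in $\done$.
\end{enumerate}
\end{lma}

\begin{proof}
Let the detector read $y_1\cdots y_r$. In state $\first$ it sees only $\beta$,
and it has no transition at step $K$. Suppose it enters $\wait(\gamma)$ at step
$j$. Then $\gamma=y_{j+K}$, and $o=1$ occurs first at step $j+K$. So it cannot
pass from $\wait(\gamma)$ to $\done$. The only remaining way to reach $\done$
is to read an accepting letter. This proves \ref{it:det1}. If $y_r$ is
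rejecting, then no transition is available at step $r$. This proves
\ref{it:det2}.

\ref{it:det3} On $y_1\cdots y_r$ the detector stays idle and passes to $\done$
at the last letter. Now consider another word of length $r$, and let $j$ be the
first position at which it differs from $y_1\cdots y_r$. No earlier letter is
rejecting. If $j\le K$, the detector starts in $\first$ and reaches $\done$ at
step $j$. If $j>K$, it starts in $\idle(\beta,\alpha)$, enters $\wait(y_j)$ at
step $j-K$, and reaches $\done$ at step $j$.
\end{proof}

\subsection*{Tilings}
We spread each step of the detector over $D$ tiles, one for each binary digit
of its counter. Let
\[
C:=\{\diamond\}\cup\bigl(\{0,1\}\times Q\times\{0,1\}\times\{0,1\}\bigr).
\]
The entries of a tile $(f,q,z,\kappa)$ are a flag marking the first column, a
state, a digit, and an incoming carry. Define
\begin{align*}
I_0&:=\{(1,q,0,\iota(q))\mid q \text{ is initial}\},\\
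I_1&:=\{(0,q,0,\kappa)\mid q\in Q,\ \kappa\in\{0,1\}\}.
\end{align*}
Let $\Hor\subseteq C\times\Gamma\times C$ consist of all triples of the forms
\begin{align*}
&\bigl((f,q,z,\kappa),\,y,\,(0,q,z',z\kappa)\bigr),\\
&\bigl((f,q,z,\kappa),\,y,\,(1,q',z',\iota(q'))\bigr)
 &&\text{with } q'\in\delta(q,y,z\kappa),\\
&(c,y,\diamond) &&\text{where $c=\diamond$ or $c$ has state $\done$.}
\end{align*}
Let $\Ver\subseteq C\times C$ consist of all pairs $(c,\diamond)$ and all pairs
\[
\bigl((f,q,z,\kappa),\,(f,q',z',\kappa')\bigr)
\quad\text{with } z'\equiv z+\kappa \pmod 2 .
\]
A \emph{tiling} for $\gamma_1\cdots\gamma_\ell\in\Gamma^*$ is a sequence
$c_0,\ldots,c_\ell$ in $C$ such that $c_0\in I_0$ and, for $1\le j\le\ell$,
\[
(c_{j-1},\gamma_j,c_j)\in\Hor,\qquad
c_j\in I_1\ \text{ if } j<D,\qquad
(c_{j-D},c_j)\in\Ver\ \text{ if } j\ge D .
\]

\begin{clm}\label{clm:tiling}
The tilings for $\gamma_1\cdots\gamma_{iD}$ that avoid $\diamond$ correspond to
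the runs on $\gamma_D\gamma_{2D}\cdots\gamma_{iD}$. The state of the tile
$c_{jD}$ is the state of the run after $j$ steps.
\end{clm}

\begin{proof}
Call $c_{jD},\ldots,c_{jD+D-1}$ the $j$th row. In row $0$ all digits are $0$,
and only the first tile has flag $1$. The relation $\Ver$ copies the flags to
all later rows. By $\Hor$, all tiles in row $j$ have the same state $q_j$. Read
the digits of this row as a binary number, least significant digit first. Then
$\Hor$ says that the entries $\kappa$ are the carries for adding $\iota(q_j)$
to this number. The relation $\Ver$ says that the next row holds the sum modulo
$K$. For the last tile of the row, $z\kappa$ is the overflow bit $o$. So the
condition on the step to the next row is
$q_{j+1}\in\delta(q_j,\gamma_{(j+1)D},o)$. These are exactly the conditions for
a run. Conversely, a run determines a tiling by the same description.
\end{proof}

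\subsection*{Counting with the Brandt monoid}
A tiling relates choices at distance $D=2^n$. We need a way to certify this
distance that small automata can check.

We view $B_2^1$ as the monoid of partial maps on $\{0,1\}$ generated by
$t\colon0\mapsto1$ and $s\colon1\mapsto0$. It has six elements and satisfies
$x^2=x^3$. Let $P:=\{0,\ldots,n\}$. For $k\in P$ define $\tau_k\in(B_2^1)^n$ by
\[
\tau_k(p):=\begin{cases}
1&\text{if } p<k,\\ t&\text{if } p=k,\\ s&\text{if } p>k
\end{cases}
\qquad(1\le p\le n).
\]
For $k\ge1$ these are the first $n$ coordinates of the generators that advance
the universal variables in \cite[Section~4]{Steindl}. We extend
$k\mapsto\tau_k$ to a morphism $\tau\colon P^*\to(B_2^1)^n$.

The tuples act coordinatewise on $\{0,1\}^n$. Identify this set with
$\{0,\ldots,D-1\}$, most significant digit first. Exactly one $\tau_k$ is
defined at a given number $v$. Namely, $k$ is the last position at which $v$
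has the digit $0$, and $k=0$ if $v=D-1$. This $\tau_k$ maps $v$ to $v+1$ modulo
$D$. For $j\ge1$ let $\rho_j\in P$ be the index that belongs to the number
$j-1$ modulo $D$. Define two languages over $P$:
\begin{itemize}
\item $R_1$ consists of the nonempty words $u$ without the letter $0$ such that
every coordinate of $\tau(u)$ is defined at $0$.
\item $R_2$ consists of the words $u$ with exactly one letter $0$ such that
every coordinate of $\tau(u)$ has a fixed point.
\end{itemize}

\begin{lma}\label{lma:ruler}
We have $R_1=\{\rho_1\cdots\rho_j\mid 0<j<D\}$ and
$R_2=\{\rho_{i+1}\cdots\rho_{i+D}\mid i\ge0\}$.
\end{lma}

\begin{proof}
For a word $u$ of length $j$, the tuple $\tau(u)$ is defined at $v$ if and only
if $u=\rho_{v+1}\cdots\rho_{v+j}$. In that case it maps $v$ to $v+j$ modulo
$D$. Also $\rho_i=0$ if and only if $D$ divides $i$. Taking $v=0$ gives the
first equation. Every coordinate of $\tau(u)$ has a fixed point if and only if
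$\tau(u)$ fixes some $v$. Then $D$ divides $j$, and $u$ contains the letter $0$
exactly $j/D$ times. This gives the second equation.
\end{proof}

Now let $X:=\Gamma\times P$. We write $u^\Gamma$ and $u^P$ for the two
projections of a word $u\in X^*$. Let $\cS(M,n):=(X,C,U,V)$, where
\begin{align*}
U&:=\{(\varepsilon,c)\mid c\notin I_0\}
 \cup\{(u,c)\mid u^P\in R_1,\ c\notin I_1\},\\
V&:=\{(c,x,d)\mid x\in X,\ (c,x^\Gamma,d)\notin\Hor\}
 \cup\{(c,u,d)\mid u^P\in R_2,\ (c,d)\notin\Ver\}.
\end{align*}
By Lemma~\ref{lma:ruler} both sets are finite, and the following holds for
$x\in X^\ell$:
\begin{gather}
\text{every tiling for $x^\Gamma$ is a solution for $x$;}\label{eq:tos}\\
\text{if $x^P=\rho_1\cdots\rho_\ell$, then every solution for $x$ is a tiling
for $x^\Gamma$.}\label{eq:sot}
\end{gather}
For $1\le i\le r$ fix a word $x^{(i)}\in X^{iD}$ whose projection to $P$ is
$\rho_1\cdots\rho_{iD}$ and whose projection to $\Gamma$ has the letter $y_j$
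at position $jD$ for $1\le j\le i$.

\begin{lma}\label{lma:system}\mbox{}
\begin{enumerate}
\item\label{it:sys1} For $1\le i\le r$, no solution for $x^{(i)}$ contains
$\diamond$.
\item\label{it:sys2} If $M$ rejects, then $\cS(M,n)$ is blocked.
\item\label{it:sys3} If $M$ accepts, then $\cS(M,n)$ is stable.
\end{enumerate}
\end{lma}

\begin{proof}
\ref{it:sys1} A solution is a tiling by \eqref{eq:sot}. Its first entry
$\diamond$ would follow a tile with state $\done$ in some row $j<i$. By
Claim~\ref{clm:tiling} we would obtain a run on $y_1\cdots y_j$ that ends in
$\done$. This contradicts Lemma~\ref{lma:detector}\ref{it:det1}.

\ref{it:sys2} By \ref{it:sys1}, \eqref{eq:sot}, and Claim~\ref{clm:tiling}, a
solution for $x^{(r)}$ yields a run on $y_1\cdots y_r$. There is no such run by
Lemma~\ref{lma:detector}\ref{it:det2}.

\ref{it:sys3} Let $B:=rD+1$ and $x\in X^B$. By
Lemma~\ref{lma:detector}\ref{it:det3} and Claim~\ref{clm:tiling}, the first
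$rD$ letters of $x^\Gamma$ have a tiling $c_0,\ldots,c_{rD}$ whose last tile
has state $\done$. Appending copies of $\diamond$ gives a tiling for
$(xy)^\Gamma$ for every $y\in X^*$. By \eqref{eq:tos} it is a solution for
$xy$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:monoid}}
\label{sec:main}

Let $L(M,n)$ be the language of the choice system $\cS(M,n)$. By
Proposition~\ref{prp:choice} and Lemma~\ref{lma:system},
\begin{equation}\label{eq:height}
\sh(L(M,n))=\begin{cases}1&\text{if $M$ accepts,}\\
2&\text{if $M$ rejects.}\end{cases}
\end{equation}
Its alphabet $A$ and the relations $\Hor$ and $\Ver$ have size polynomial in
$n$ and the size $|M|$ of $M$. The sets $U$ and $V$ are much larger, but we do
not need to list them.

\begin{lma}\label{lma:size}
From $M$ and $n$ one can compute
\begin{enumerate}
\item\label{it:size1} a regular expression for $L(M,n)$, in time polynomial in
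$|M|$ and $n$;
\item\label{it:size2} a finite aperiodic monoid recognizing $L(M,n)$, with the
morphism and the accepting subset, in time polynomial in $|M|$ and $2^n$.
\end{enumerate}
\end{lma}

\begin{proof}
\ref{it:size1} Let $Z$ be as in \eqref{eq:Z}, and set
\[
Z_c:=\{u\in Z\mid(\bar u,c)\notin U\},\qquad
Z_{c,d}:=\{v\in Z\mid(c,\bar v,d)\notin V\}.
\]
Then $L(M,n)$ is the union of $Z$, the words that are not orderly, the words
with at least three defects, and the languages
\[
Z_c\,ba_c\,Z\quad(c\in C),\qquad
Z\,ba_c\,Z_{c,d}\,ba_d\,Z\quad(c,d\in\Z_m).
\]
We have seen short expressions for the first three sets. It remains to treat
$Z_c$ and $Z_{c,d}$.

Call a language \emph{simple} if it has a DFA whose number of states is bounded
by an absolute constant. State elimination turns such a DFA into an expression
with $O(|A|)$ symbols. Each of $R_1$ and $R_2$ is defined by $n+O(1)$ simple
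conditions, since one coordinate of $\tau(u)$ takes only six values. So their
complements are unions of $n+O(1)$ simple languages.

A word $u\in Z$ lies in $Z_c$ if and only if one of the following holds:
\begin{itemize}
\item $\bar u=\varepsilon$ and $c\in I_0$;
\item $\bar u\ne\varepsilon$, and $c\in I_1$ or $\bar u^P\notin R_1$.
\end{itemize}
If $c=0$ or $d=0$, then $Z_{c,d}=Z$. Otherwise recall that the words in $R_2$
have length $D\ge2$. So $v\in Z$ lies in $Z_{c,d}$ if and only if one of the
following holds:
\begin{itemize}
\item $\bar v=\varepsilon$;
\item $|\bar v|=1$ and $(c,\bar v^\Gamma,d)\in\Hor$;
\item $|\bar v|\ge2$, and $(c,d)\in\Ver$ or $\bar v^P\notin R_2$.
\end{itemize}
Thus each $Z_c$ and each $Z_{c,d}$ is an explicit union of $O(n)$ simple
languages.

\ref{it:size2} For $u\in X^*$ let $\mu(u)$ record the tuple $\tau(u^P)$, the
number of letters $0$ in $u^P$ counted up to $2$, and the word $u$ itself if
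$|u|\le1$. Then $\mu$ is a morphism to a monoid that has at most
$3\cdot6^n(|X|+2)$ elements and satisfies $x^2=x^3$. Membership of $(u,c)$ in
$U$ and of $(c,u,d)$ in $V$ depends on $u$ only through $\mu(u)$.

Let $w\in A^+$ be orderly with at most two defects. The defects divide $w$ into
at most three parts. The \emph{profile} of $w$ consists of its first and last
letter, the sequence of the types of its defects, and the values of $\mu$ on
the skeletons of the parts. The empty word has a profile of its own, and all
remaining words share the profile $\infty$.

The profile of $w$ determines whether $w$ is bad. The profile of $ww'$ can be
computed from those of $w$ and $w'$, because the last letter of $w$ and the
first letter of $w'$ show what happens at the junction. Hence the profiles form
a monoid that recognizes $L(M,n)$. It has $|A|^{O(1)}6^{3n}$ elements, and its
table can be computed within the stated time.

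If $w^2$ is not clean, then $w^4$ and $w^5$ both have profile $\infty$. If
$w^2$ is clean, then so are all powers of $w$, and $w^4$ and $w^5$ have the
same profile since $\mu(\bar w)^2=\mu(\bar w)^3$. So the monoid is aperiodic.
\end{proof}

To reach greater heights and a two-letter alphabet we use two classical
results. The \emph{cycle rank} of a finite digraph $G$ is $0$ if $G$ has no
cycle. If $G$ is strongly connected and has an edge, it is one more than the
least cycle rank of a graph obtained from $G$ by deleting one vertex. In all
other cases it is the greatest cycle rank of a strongly connected component.
Passing to a subgraph does not increase the cycle rank.

\begin{thm}[Eggan \cite{Eggan}]\label{thm:eggan}
The star height of a regular language is the least cycle rank of an NFA that
accepts it, where $\varepsilon$-transitions and several initial states are
allowed.
\end{thm}

\begin{thm}[McNaughton \cite{McN}; see also \cite{HH,GH}]\label{thm:binary}
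Let $\sigma\colon\{g_1,\ldots,g_d\}^*\to\{0,1\}^*$ be the morphism with
$\sigma(g_i)=0^i1^{d-i+1}$. Then $\sh(\sigma(L))=\sh(L)$ for every regular
language $L$ over $\{g_1,\ldots,g_d\}$.
\end{thm}

The next lemma follows the pattern of Eggan's examples of large star height. We
include a proof.

\begin{lma}\label{lma:lift}
Let $L$ be a nonempty regular language, let $L'$ be a copy of $L$ over a
disjoint alphabet, and let $\#$ and $\$$ be new letters. Then
$L^\uparrow:=(L\#L'\$)^*$ has star height $\sh(L)+1$.
\end{lma}

\begin{proof}
Clearly $k:=\sh(L^\uparrow)\le\sh(L)+1$. By Theorem~\ref{thm:eggan} some NFA of
cycle rank $k$ accepts $L^\uparrow$. We may assume that each of its states lies
on an accepting path. The \emph{side} of a state is the number of letters $\#$
minus the number of letters $\$$ in a word that leads to it from an initial
state. All such words have a common completion to a word in $L^\uparrow$. So
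the side is well defined, and it is $0$ or $1$.

Let $W$ be a strongly connected component. Let $\cA_W$ be the automaton induced
on the states of side $0$ in $W$. Its initial states are those entered by a
$\$$-transition, and its final states are those left by a $\#$-transition. If
$\cA_W$ accepts $v$, then $v$ contains neither of the new letters, and $\$v\#$
is a factor of a word in $L^\uparrow$. Thus $\cA_W$ accepts a subset of $L$. In
the same way the states of side $1$ in $W$ yield an automaton $\cA'_W$ that
accepts a subset of $L'$.

If one of these two inclusions is proper, choose a missing word $v$, and call
$\$v\#$ or $\#v\$$, respectively, the \emph{witness} for $W$. It labels no path
inside $W$. Take a nonempty word $z\in L^\uparrow$ that has all witnesses as
factors. Let $N$ be the number of components. An accepting path for $z^N$
changes its component fewer than $N$ times. So it reads some copy of $z$ inside
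a single component $W$. This component has an edge and has no witness.

Delete a state from $W$ so that the cycle rank drops below $k$. One of $\cA_W$
and $\cA'_W$ does not contain that state. Hence $L$ or $L'$ is accepted by an
automaton of cycle rank less than $k$, and $\sh(L)<k$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:monoid}]
An expression can be converted to an NFA in polynomial time, and a recognizing
monoid to a DFA. So all upper bounds follow from Theorem~\ref{thm:kirsten}.

Consider a problem in \twoexpspace{} or \expspace. It is decided by a
deterministic machine $M_0$ with a single one-sided tape. For an input $w$ let
$M$ be the machine that writes $w$ on a blank tape and then runs $M_0$. We can
construct $M$ in polynomial time.

If the problem is in \twoexpspace, then $M$ stays within $2^{2^n}$ cells for
some $n$ that is polynomial in $|w|$. By Lemma~\ref{lma:size}\ref{it:size1} we
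can compute an expression for $L(M,n)$, and hence an NFA, in polynomial time.

If the problem is in \expspace, then we can take $n=O(\log(|w|+2))$. By
Lemma~\ref{lma:size}\ref{it:size2} we can compute an aperiodic monoid that
recognizes $L(M,n)$, and hence a DFA, in polynomial time.

In both cases \eqref{eq:height} shows that $M_0$ accepts $w$ if and only if
$\sh(L(M,n))\le1$. This proves Theorem~\ref{thm:monoid}.

Now apply Lemma~\ref{lma:lift} $h-1$ times, and then Theorem~\ref{thm:binary}.
The result is a language over $\{0,1\}$ of star height $h$ if $M_0$ accepts
$w$, and of star height $h+1$ otherwise. Each of these $h$ steps can be
performed in polynomial time on expressions and on DFAs. Since $h$ is fixed,
Theorem~\ref{thm:main} follows.
\end{proof}

\section{Long expressions of star height one}
\label{sec:length}

In the proof of Proposition~\ref{prp:choice} we spent one star on each choice
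until the constant choice $\diamond$ took over. We now show that this cannot be
avoided.

\begin{proof}[Proof of Theorem~\ref{thm:length}]
Let $k:=2^{2^{n-1}}$. There is a machine $M$ of size $O(n)$ that marks off $k$
cells, counts through all binary words of length $k$, and accepts, using $O(k)$
cells in total. For large $n$ it stays within $K=k^2$ cells. It runs for at
least $2^k$ steps, and so $r>2^k$.

We make one change in $\cS(M,n)$. Each tile other than $\diamond$ receives an
extra bit, and $\Hor$ requires this bit to differ for two consecutive such
tiles. Every old tiling can be equipped with alternating bits, and every new
tiling becomes an old one when the bits are erased. Hence
Lemmas~\ref{lma:system} and~\ref{lma:size} remain valid. The resulting language
has star height one, an expression of length $n^{O(1)}$, and a DFA of size
$2^{O(n)}$. In addition,
\begin{equation}\label{eq:norepeat}
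(c,x,c)\in V\quad\text{for all } x\in X \text{ and } c\in C\setminus\{\diamond\}.
\end{equation}

Take an expression of star height one for this language, and let $S$ be its
number of stars. Apply Lemma~\ref{lma:extract} to the word $x^{(r)}$, which has
length $rD$. The solution it provides avoids $\diamond$ by
Lemma~\ref{lma:system}\ref{it:sys1}. By \eqref{eq:norepeat}, all $rD$ indices
are counted in the second assertion of Lemma~\ref{lma:extract}. Thus
$S>rD>2^k$.
\end{proof}

\section{Conclusion}

Theorem~\ref{thm:main} gives the exact complexity of $\SH(h)$ for expressions,
NFAs, and DFAs. The positive and the negative instances of our reduction differ
in star height by exactly one. We do not know whether a larger gap makes the
problem easier.

\begin{prb}
Fix $h\ge3$. Given a DFA, how hard is it to distinguish star height one from
star height at least $h$?
\end{prb}

The languages in Section~\ref{sec:choice} rely on the fact that a defect cannot
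be undone by later letters. Nothing of this kind is available if the letters
act as permutations.

\begin{prb}
What is the complexity of $\SH(h)$ for languages given by DFAs whose transition
monoid is a group?
\end{prb}

\end{document}
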